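\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Not}[Thm]{Notation}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\Db{\mathrm D^b}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\bA{\mathbf A}\def\bM{\mathbf M}\def\bW{\mathbf W}
\def\DD{\mathbb D}\def\Op{\mathsf{Op}}\def\se{\mathsf e}\def\fm{\mathfrak m}
\def\hot{\mathbin{\hat\otimes}}\def\vot{\mathbin{\bar\otimes}}
\def\tF{\widetilde F}\def\hE{\widehat{\mathcal E}}
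\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\im}{Im}

\title{Stability Conditions on K\"ahler Manifolds with Rational Spherical Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $\omega$ be a K\"ahler class whose periods on two-spheres are rational. We show that, for all large $t$, the category $\Db(X)$ has a locally finite geometric Bridgeland stability condition with central charge $-\int e^{-it\omega}\ch(-)\td(X)$. Such a class $\omega$ exists when $X$ is projective, when $\pi_2(X)$ is finite, and when all holomorphic two-forms become exact on the universal cover.

The proof uses no projective embedding. We realize the real-rooted central charges of Li's real reduction as $L^2$-Euler characteristics, using generic Steiner bundles over von Neumann algebras of free products. We then reach the stability conditions from $\Coh(X)$ by $n$ tilts.
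\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Bridgeland's stability conditions \cite{Bri07} were modelled on Douglas's $\Pi$-stability, whose parameter is a complexified K\"ahler class. It is therefore natural to look for them near the large volume limit of any compact K\"ahler manifold.

For projective manifolds they are now known to exist. Li \cite{Li25} proposed a family governed by interlacing polynomials and reduced existence to the case of projective space. He then proved existence in \cite{Li26}. Mass-Hom bounds and the full support property followed in \cite{LLL26} and \cite{Che26}. This construction starts from a projective embedding. The non-projective constructions in the literature known to us concern surfaces, as in \cite{HMS08}, and generic complex tori \cite{Mei12}, whose only proper subvarieties are points.

The aim of this paper is to replace projectivity, in every dimension, by a topological condition.

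\subsection{Main result}
Let $X$ be a connected compact K\"ahler manifold of dimension $n$. Write $\Db(X)$ for the derived category of complexes of $\cO_X$-modules with bounded coherent cohomology.

\begin{Def}
A class in $H^2(X,\R)$ is \emph{spherically rational} if its integral over every map $S^2\to X$ is rational.
\end{Def}

\begin{Thm}\label{thm:main}
Let $\omega$ be a spherically rational K\"ahler class. For $t\gg0$ there is a locally finite stability condition $\sigma_t=(\cP_t,Z_t)$ on $\Db(X)$ with
\[
Z_t(S)=-\int_Xe^{-it\omega}\ch(S)\td(X).
\]
It has the following properties.
\begin{enumerate}[(1)]
\item (Geometric) All skyscraper sheaves are stable of phase $1$.
\item (Bogomolov--Gieseker type bound) There is a constant $\kappa$, independent of $t$, such that every semistable $S$ satisfies
\[
\sum_{j=0}^nt^j\Big|\int_X\omega^j\ch(S)\td(X)\Big|\leq\kappa|Z_t(S)|.
\]
\item (Mass-Hom bound) For each $E\in\Db(X)$ there is $\kappa_E$ such that every semistable $S$ satisfies $\sum_i\dim\Hom(E,S[i])\leq\kappa_E|Z_t(S)|$.
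\item (Tilting) The heart $\cP_t((\frac12,\frac32])$ is obtained from $\Coh(X)$ by $n$ tilts.
\end{enumerate}
\end{Thm}

By Kodaira's criterion, $X$ is projective if it has no nonzero holomorphic two-form. For stability conditions it is enough that the two-forms have no periods on spheres.

\begin{Cor}\label{cor:main}
Assume that every holomorphic two-form on $X$ becomes exact on the universal cover. Then $\Db(X)$ has locally finite geometric stability conditions. If $\pi_2(X)$ is finite, for example if $X$ is aspherical, then Theorem \ref{thm:main} holds for every K\"ahler class.
\end{Cor}
\begin{proof}
Take a rational class close to a K\"ahler class. Its $(1,1)$-part is K\"ahler and has the same periods on spheres. If $\pi_2(X)$ is finite, all periods on spheres vanish.
\end{proof}

\begin{Rem}\label{rem:intro}
We comment on the scope of the theorem.
\begin{enumerate}[(1)]
\item The hypothesis passes to products, submanifolds, finite covers, blow-ups and projective bundles. For rational $\omega$ we obtain a new proof of the existence theorem of \cite{Li26}.
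\item Part (4) extends to every dimension the tilting construction proposed for threefolds in \cite{BMT14}. For projective threefolds, compare \cite{CF26}.
\item We do not settle existence on all compact K\"ahler manifolds. A simply connected manifold satisfies the hypothesis only if it is projective. In particular, non-projective hyperk\"ahler manifolds are not covered.
\item We use Bridgeland's original definition of a locally finite stability condition. Part (2) is a support inequality in $\R^{n+1}$, but for irrational $\omega$ the vectors involved need not lie in a lattice. We do not prove the lattice version of the support property in general. It does hold for rational $\omega$ and for tori; see Remark \ref{rem:support}.
\end{enumerate}
\end{Rem}

\subsection{Reduced central charges as dimensions}
A multiple of $\omega$ is the curvature of a line bundle on the universal cover, on which $\pi_1(X)$ acts projectively. As in \cite{Gro91,Eys00}, this gives a positive bundle $V$ on $X$ whose fibre is a finite von Neumann algebra. Its cohomology has real-valued dimensions.

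In the real reduction of \cite{Li25}, a stability condition is described by a pencil of real central charges with interlacing roots, whose hearts are ordered by the roots. We realize each linear factor of such a charge as the cone of a generic map from a trivial bundle to $V$. Here ``generic'' means that the coefficients of the map generate a free group. The tensor product $F$ of these cones tests whether an object $S$ lies above or below a given phase, according to the degrees in which $S\otimes F$ has cohomology. This is in the spirit of Faltings' criterion on curves \cite{Fal93}.

\subsection{Separation by coherent complexes}
A class in $H^0(S\otimes F)$ is a map to $S$ from an object of infinite rank. To destabilize $S$ we need a coherent object, and $X$ may have no positive line bundle from which to build one. The main step of the paper, Proposition \ref{prop:sep}, produces a morphism $I\to S$ in $\Db(X)$ with two properties. It is nonzero on $H^0(-\otimes F)$, and it is zero on $H^{>0}$ after a twist that depends on neither $S$ nor $F$.

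The twist is uniform because $\mathcal End(F)$ contains an algebra of bounded regularity that includes the rank one operators. This algebra is built from the operators with finite rank commutators that appear in Linnell's proof of the Atiyah conjecture for free groups \cite{Lin93}. They form a dual system in Voiculescu's sense; see \cite{MSY19}. We also use their $L^q$-boundedness, which is due to Mei and Ricard \cite{MR17}.

\subsection*{Organization of the paper}
Section \ref{sec:vn} sets up the cohomology of Banach bundles. Section \ref{sec:tests} introduces the test objects and proves the numerical estimates. Section \ref{sec:sep} proves Proposition \ref{prop:sep}, and nothing else from that section is used later. Section \ref{sec:tilt} carries out the tilts and proves Theorem \ref{thm:main}. Appendix \ref{sec:app} contains two elementary lemmas.

\section{Bundles with von Neumann coefficients}\label{sec:vn}
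\subsection{Notions and definitions}
We write $\Coh_p$ for the coherent sheaves with support of dimension at most $p$, and $\DD=R\mathcal Hom(-,\Omega^n_X[n])$. The projective tensor product of Banach spaces is $\hot$, and the von Neumann tensor product is $\vot$.

A \emph{form} is a Banach-valued $(0,*)$-form $u$ such that $u$ and $\bar\partial u$ are H\"older continuous of exponent $\frac12$. The Dolbeault lemma holds for these forms, and global forms make up a Banach space.

A \emph{Banach complex} $E$ is a bounded graded Banach bundle with an operator $D$ of degree one on its forms, such that $D^2=0$. Locally $D=\bar\partial+A$ for an endomorphism-valued form $A$. We write $\Gamma(E)$ for the complex of global forms, $H^i(E)$ for its cohomology, and $E(x)$ for the fibre complex. Morphisms, homotopies, cones, $\mathcal Hom$ and $\hot$ are defined as usual.

By \cite{Blo10,BSW23}, the category $\Db(X)$ is the homotopy category of Banach complexes of finite rank. An object with cohomology sheaves in degrees $[a,b]$ has a model in degrees $[a-n,b]$. Our other complexes are built from these and from holomorphic Banach bundles, so they are locally homotopy equivalent to complexes of holomorphic bundles.

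We say that $E$ has \emph{amplitude $\leq b$} if every $E(x)$ is split exact in degrees $>b$. Cancelling terms from the top then shows that $E$ is homotopy equivalent to a complex in degrees $\leq b$.

\begin{Not}
Put $\Pi=\pi_1(X)$. After multiplying $\omega$ by an integer, a K\"ahler form in this class pulls back to the curvature of a Hermitian line bundle on the universal cover. This bundle is unique up to isomorphism, so $\Pi$ acts on it projectively, with a unitary cocycle. Let $R_m$ be the von Neumann algebra of $\Pi$ twisted by the $m$-th power of the cocycle. Pushing the $m$-th power of the line bundle down to $X$ gives a holomorphic bundle $V_m$ of free right $R_m$-modules of rank one.

Fix a finite cover of $X$ by coordinate balls, with strictly convex K\"ahler potentials $\varphi_i$ defined near their closures. The transition functions of $V_m$ have the form $f_{ij}^mu_{ij}$, where $f_{ij}$ is holomorphic with $|f_{ij}|=e^{\varphi_i-\varphi_j}$, and $u_{ij}$ is a locally constant unitary. An \emph{$m$-bundle} is any Banach bundle with transition functions of this form, the $u_{ij}$ being surjective isometries.
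\end{Not}

\subsection{Serre vanishing}
\begin{Lem}\label{lem:serre}
Given the cover and $e>0$, there is $m_0$ with the following property. Let $E$ be a Banach complex in degrees $\leq b$, trivialized on the cover. Assume that its transition functions are $f_{ij}^mg_{ij}$, with $m\geq m_0$, $\|g_{ij}\|\leq e$ and $\|A\|\leq e$. Then $H^{>b}(E)=0$, and $H^b(E)\to H^b(E(x))$ is surjective for every $x$.
\end{Lem}
\begin{proof}
Use the norms $\sup e^{-m\varphi_i}|u|$. Consider the Koppelman formula of \cite{BA82} with weight $e^{2m\langle\partial\varphi_i(\zeta),z-\zeta\rangle}$. It gives an operator $h_i$ with $u=\bar\partial h_iu+h_i\bar\partial u$ for compactly supported forms of positive degree. By convexity, its weighted kernel is bounded by a constant times
\[
e^{-cm|z-\zeta|^2}\sum_{j<n}m^j|z-\zeta|^{2j+1-2n}.
\]
So $\|h_i\|=O(m^{-1/2})$, with values in any Banach space.

Put $h=\sum\chi_i'h_i\chi_i$, where $(\chi_i)$ is a partition of unity and $\chi'_i$ is a cutoff equal to $1$ on $\supp\chi_i$. In total degree $>b$ every component has positive form degree. There we get $Dh+hD=1+O(m^{-1/2})$, and a Neumann series proves the vanishing.

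For the surjectivity, apply the vanishing to the tensor product of $E$ with the ideal sheaf of $x$. These ideals have uniformly bounded models in degrees $\leq0$, obtained by restricting a model of the ideal of the diagonal.
\end{proof}

After refining the cover, the lemma applies to any fixed complex of amplitude $\leq b$ twisted by an $m$-bundle with $m\gg0$.

\subsection{Finiteness and Riemann--Roch}
Let $A$ be a Banach algebra. An \emph{$A$-complex} is a Banach complex $G$ of finitely generated projective right $A$-modules. For a Banach left $A$-module $\Lambda$, put $G(\Lambda)=G\otimes_A\Lambda$.

\begin{Lem}\label{lem:perf}
There is a bounded complex $\mathbf P$ of finitely generated projective $A$-modules with quasi-isomorphisms $\mathbf P\otimes_A\Lambda\to\Gamma(G(\Lambda))$, natural in $\Lambda$.
\end{Lem}
\begin{proof}
This is the argument of \cite{MF79}. We may use smooth forms. Since $D$ is elliptic with scalar symbol, the identity is homotopic to an operator with a smooth $A$-valued kernel. Such an operator is the sum of one that factors through some $A^r$ and one of small norm. So in the top degree, $D$ together with a map from $A^r$ is split surjective. Pass to the kernel and descend through the degrees. Every operator used also acts on $\Lambda$-valued forms.
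\end{proof}

From now on, $R$ denotes a von Neumann algebra with a faithful normal tracial state $\tau$. We use the dimension of arbitrary $R$-modules from \cite[Chapter 6]{Luc02}, which is additive in exact sequences. The \emph{rank} of a map is the dimension of its image. For an $R$-complex $G$, put
\[
h^i(G)=\dim_RH^i(G),\qquad \|G\|=\sum_ih^i(G),\qquad\chi(G)=\sum_i(-1)^ih^i(G).
\]
By Lemma \ref{lem:perf}, these numbers are finite and are unchanged by trace-preserving extension of scalars. For $1\leq q\leq\infty$, the map $H^i(G)\to H^i(G(L^q(R)))$ has kernel and cokernel of dimension zero.

The tensor product of an $R$-complex and an $R^\circ$-complex is taken over $R\vot R^\circ$. Thus \emph{each factor has its own copy of the coefficients}. The bundle $V_m\otimes V_{m'}$ is obtained from $V_{m+m'}$ by extension of scalars.

For $S\in\Db(X)$, Hodge theory gives $h^i(S\otimes G)=h^{-i}(\DD S\otimes G^\vee)$. The $L^2$-index theorem for projective actions \cite{Ati76,Gro91}, applied to a finite rank model of $S$, gives
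\begin{equation}\label{eq:rr}
\chi(S\otimes V_m)=\int_Xe^{m\omega}\ch(S)\td(X).
\end{equation}

\begin{Lem}\label{lem:res}
\begin{enumerate}[(1)]
\item After extension of scalars, every $R$-complex is a homotopy retract of an iterated extension of shifts of bundles $V_{-m}$.
\item There is $d_0$ with the following property. For every $m\gg0$ there are an extension of scalars $W$ of $V_m$ to some algebra $R$, a bounded complex $\bW$ of holomorphic $R$-bundles in degrees $\leq0$, and a map $\bW\to W$ whose cone has amplitude $\leq-n-1$. Each term of $\bW$ is a sum of $j$-bundles with $|j|\leq d_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $G$ have amplitude $\leq b$. Apply Lemma \ref{lem:serre} to the complex of $(R\vot R_{-m})$-linear maps from $V_{-m}$ to $G$. By compactness, we get a morphism $V_{-m}^{\oplus r}[-b]\to G$ whose cone has amplitude $\leq b-1$. Repeat this until the cone has such low amplitude that the map from $G$ to it is null-homotopic.

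(2) Apply the same procedure to $\cO_\Delta$ on $X\times X$, with the bundles $V_{-j}\boxtimes V_{-j}$. At each stage the cone has a single cohomology sheaf, in its lowest degree. We therefore get a complex of holomorphic bundles mapping to $\cO_\Delta$, with scalars extended, and we stop when the cone has amplitude $\leq-2n-1$.

Tensor with $V_m$ on the second factor and push forward to the first. For $m\gg0$, each term pushes forward to $V_{-j}$ tensored with a finitely generated projective module. The amplitude of the cone rises by at most $n$.
\end{proof}

\section{Generic sections and reduced central charges}\label{sec:tests}
\subsection{Generic Steiner bundles}
Replace $\omega$ by a multiple and put $V=V_1$. Lemma \ref{lem:serre} gives sections $v_1,\dots,v_N$ of $V$, with coefficients in $\ell^1(\Pi)$, such that at each point one of them is invertible. We list every section twice. We also refine the cover so that on each member one $v_\mu$ is invertible. These data are now fixed.

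Let $\mathbb F$ be the free group on letters $g_\nu$, where $\nu=(i,\mu)\in\{1,2\}\times\{1,\dots,N\}$. Write $L(-)$ for the group von Neumann algebra, and put
\[
R'=R_1*L(\Z),\qquad M=R'*L(\mathbb F).
\]
So $M$ is a twisted von Neumann algebra of the group $\Pi*\Z*\mathbb F$. Extend the scalars of $V$ to $M$, and set
\[
s=(s_1,s_2)\colon\cO_X\otimes M^2\to V,\qquad s_i=\sum_\mu v_\mu g_{(i,\mu)}.
\]
Choose increasing projections $q_a\in L(\Z)$ of trace $a\in[0,1]$. For $0<a<2$, put $p_a=q_{\min(a,1)}\oplus q_{\max(a-1,0)}$. Define complexes in degrees $-1,0$ by
\[
C^a=[\cO_X\otimes p_aM^2\xrightarrow{s}V],\qquad K=C^1.
\]
The complex $K$ plays the role of the structure sheaf of a generic hyperplane section.

\begin{Lem}\label{lem:bundle}
At every point, $s|_{p_aM^2}$ is split injective for $a<1$ and split surjective for $a>1$.
\end{Lem}
\begin{proof}
Fix a point, and assume that $v_1$ is invertible there. Multiplying $g_{(1,1)}$ by a scalar of modulus one defines an automorphism of $M$. The kernels of the resulting transforms of $s_1$ all have the same dimension. They are distinct eigenspaces of one operator, so they vanish. Hence $s_1$ is injective.

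Next we show that $s$ is onto. After a change of frame, $\sum v_\mu v_\mu^*=1$ and $\|v_\mu\|_2^2\leq\frac12$. Let $\ell_\nu$ be the projection of $L^2(M)$ onto the words beginning with $g_\nu$. The spaces $\overline{R_1\ell_\nu L^2(M)}$ are mutually orthogonal. If $y_\nu$ is the component of $y$ in this space, then $\|\ell_\nu v_\mu^*y\|\leq\|v_\mu\|_2\|y_\nu\|$.

Split $s^*y$ according to $g_\nu^{-1}=g_\nu^{-1}(1-\ell_\nu)+g_\nu^{-1}\ell_\nu$. The operators $g_\nu^{-1}(1-\ell_\nu)$ have orthogonal ranges, so the first part has squared norm at least $(2-\frac12)\|y\|^2$. By Cauchy--Schwarz, the second part has norm at most $\|y\|$. So $s^*$ is bounded below.

Two free projections whose traces sum to less than $1$ have a product of norm less than $1$; see \cite{VDN92}. Let $z$ be injective, and let $q$ be a projection of trace less than $1$ that is free from $|z|$. Applying this fact to $q$ and a small spectral projection of $|z|$ shows that $z$ is bounded below on the range of $q$.

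With $z=s_1$ this settles $a<1$. For $a>1$, the second projection $\ker s\to M$ is an injection between modules of dimension one, so its adjoint $z$ is injective. Taking $q=1-q_{a-1}$ shows that $\ker s+p_aM^2=M^2$.
\end{proof}

We call $C^a$ for $a<1$, and $C^a[-1]$ for $a>1$, the \emph{Steiner bundles}. They are homotopy equivalent to nonzero holomorphic bundles in degree zero.

\begin{Lem}\label{lem:asym}
Let $G$ be a tensor product of $p$ copies of $K$ and some Steiner bundles. For $S\in\Db(X)$, put $h^i(m)=h^i(S\otimes G\otimes V_m)$.
\begin{enumerate}[(1)]
\item For $m\gg0$, the function $h^i(m)$ is a polynomial. It is zero if and only if $\cH^i(S)\in\Coh_{p-1}$.
\item For $m\ll0$, it is a polynomial. It is zero if and only if $\cH^{-i-p}(\DD S)\in\Coh_{p-1}$.
\item If $\dim\supp S<p$, then $h^i(m)=0$ for all $m$. If $\dim\supp S=p$, then $h^i(m)$ is independent of $m$.
\end{enumerate}
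\end{Lem}
\begin{proof}
First let $S$ be a sheaf, and replace each $K$ by $C^a$ with $a<1$. There is then no negative cohomology. By Lemma \ref{lem:serre} and the two-term resolution of $C^a$, there is no positive cohomology once $m$ exceeds a bound independent of $a$. Letting $a\to1$ gives $h^i(m)=0$ for $i\neq0$.

For general $S$ it follows that $h^i(m)=\chi(\cH^i(S)\otimes G\otimes V_m)$ for $m\gg0$. Now \eqref{eq:rr} gives (1). Part (2) follows in the same way by duality, approximating $K^\vee[1]$ by the bundles $(C^a)^\vee[1]$ with $a>1$.

The tensor product of the cones of $v_1,\dots,v_N$ is contractible. So vanishing at $m+1,\dots,m+N$ in all degrees implies vanishing at $m$. This gives the first claim of (3). The second follows from
\begin{equation}\label{eq:twist}
|h^i(m+1)-h^i(m)|\leq\|S\otimes G\otimes K\otimes V_m\|.\qedhere
\end{equation}
\end{proof}

\subsection{Comparing test objects}
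\begin{Not}
Let $t\geq1$, and put $x=e^\omega-1$ and $y=tx$. For $\theta\in(0,1)$, let
\[
C_\theta=C^a\quad\text{with }a=1-\cot(\pi\theta)/t,\qquad C_{\theta+j}=C_\theta[j]\quad(j\in\Z).
\]
This is defined when $0<a<2$, hence for fixed $\theta\notin\Z$ and $t\gg0$. Whenever a factor $C_\theta$ occurs, we multiply all dimensions by $t|\sin\pi\theta|$. With this convention its Chern character is $\cos\pi\theta+y\sin\pi\theta$. It is a Steiner bundle for $0<|\theta|<\frac12$, and $C_{1/2}$ is $K$ with weight $t$.

Fix $0\leq k\leq n$, called the \emph{level}. For $\theta=(\theta_1,\dots,\theta_d)$, put
\[
F_\theta=K^{\otimes(n-k)}\otimes C_{\theta_1}\otimes\dots\otimes C_{\theta_d},\qquad h^i_\theta(S,m)=h^i(S\otimes F_\theta\otimes V_m).
\]
Given $c\geq0$, we call $S$ \emph{$\theta$-positive} if $h^i_\theta(S,m)=0$ for $i>0$ and $m\geq c$. We call it \emph{$\theta$-negative} if $h^i_\theta(S,m)=0$ for $i\leq0$ and $m\leq-c$.

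Let $\cD_k$ be the quotient of $\Db(X)$ by the objects with support of codimension $>k$. By Lemma \ref{lem:asym}, both notions depend only on the image of $S$ in $\cD_k$.
\end{Not}

\begin{Lem}\label{lem:mono}
Let $\theta\leq\theta'$ coordinatewise, with no coordinate in $\frac12\Z$. For the same $c$, every $\theta$-positive object is $\theta'$-positive, and every $\theta'$-negative object is $\theta$-negative.

The last coordinate of the parameter in the hypothesis may also equal $\frac12$, under an extra assumption. Let $G$ be its test object with the last factor removed. The assumption is that $h^i(S\otimes G\otimes V_m)=0$ for $i\geq2$ and $m\gg0$ in the positive case, and for $i\leq0$ and $m\ll0$ in the negative case.
\end{Lem}
\begin{proof}
Change one coordinate at a time, beginning with the last. After a shift, the factor being changed is some $C^a$. Let $G$ be the product of the other factors, and write $H^i(m)=H^i(S\otimes G\otimes V_m)$. The differential of $C^a$ maps $a$ copies of $H^i(m)$ to $H^i(m+1)$. We work modulo modules of dimension zero.

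Positivity says that, for $m\geq c$, this map is surjective for $i\geq1$ and injective for $i\geq2$. So $h^i(m+1)=a\,h^i(m)$ for $i\geq2$. If $a\neq1$, Lemma \ref{lem:asym} forces these numbers to vanish. If $a=1$, the extra assumption does. Positivity is therefore preserved when we enlarge the source of $C^a$. It is also preserved when we replace $C^a$ by any $C^{a'}[j]$ with $j\geq1$.

Negativity says that, for $m\leq-c$, the map is injective for $i\leq1$ and surjective for $i\leq0$. In the same way, $h^i(m)=0$ for $i\leq0$ and $m\leq1-c$. So we may shrink the source, or replace $C^a$ by $C^{a'}[-j]$.
\end{proof}

\subsection{Bounds for the numerical characters}
Define
\[
\fm_k(S)=\sum_{j=0}^kt^j\,\|S\otimes K^{\otimes(n-k+j)}\|.
\]
This is subadditive in triangles. By Lelong's theorem, the volumes of subvarieties of $X$ are bounded below by some $c_X>0$. Lemma \ref{lem:asym} and \eqref{eq:rr} then give
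\begin{equation}\label{eq:gap}
\fm_k(S)\geq c_X\,t^{\dim\supp S-n+k}\qquad\text{if }S\neq0\text{ in }\cD_k.
\end{equation}

Call a polynomial $P$ \emph{stable} if $P(0)=-1$ and all its roots lie in the open lower half-plane. For a stable $P$ of degree $d>k$, put
\[
Z_{k,P}(S)=\int_Xx^{n-k}P(y)\ch(S)\td(X).
\]
Lemma \ref{lem:poly} provides a path $\theta(\phi)\in\R^d$ with strictly decreasing coordinates, such that
\begin{equation}\label{eq:pencil}
\im\big(e^{-i\pi\phi}Z_{k,P}(S)\big)=\lambda(\phi)\,\chi(S\otimes F_{\theta(\phi)}),\qquad F_{\theta(\phi-1)}\cong F_{\theta(\phi)}[1].
\end{equation}
Here $\lambda(\phi)>0$ depends only on $P$ and $\phi$. For $0<\phi<1$, all coordinates of $\theta(\phi)$ lie in $(-\frac12,\frac12)$.

Call $\phi$ \emph{admissible} if $\theta(\phi)$ has no coordinate in $\frac12\Z$. This excludes a discrete set. We say that $S$ is \emph{above} $\phi$ if it is $\theta(\phi)$-positive, and \emph{below} $\phi$ if it is $\theta(\phi)$-negative.

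\begin{Lem}\label{lem:num}
Fix $P$, $c$, a number $0<\delta<\frac14$, and admissible phases $\phi_1<\phi_2<\phi_1+\frac12$. There is $\kappa$ such that the following holds for $t\gg0$. If $0\neq S\in\cD_k$ is above $\phi_1$ and below $\phi_2$, then
\[
\fm_k(S)\leq\kappa|Z_{k,P}(S)|,\qquad\tfrac1\pi\arg Z_{k,P}(S)\in(\phi_1-\delta,\phi_2+\delta).
\]
\end{Lem}
\begin{proof}
All implied constants are independent of $t$ and $S$. Consider the box $\theta(\phi_1)\leq\theta\leq\theta(\phi_2-1)$, whose sides have lengths in $(0,1)$. By Lemma \ref{lem:mono}, at each corner $\theta$ we have $h_\theta^{>0}(S,c)=0$ and $h_\theta^{<0}(S,-c)=0$.

Up to shifts, $C_\theta$ is an extension of $K$ with weight $O(t)$ and a trivial bundle with weight $O(1)$. Repeated use of \eqref{eq:twist} therefore gives
\[
\sum_{i\neq0}h^i_\theta(S,0)=O(\fm_k(S)/t),\qquad\text{and so}\qquad\chi(S\otimes F_\theta)=\|S\otimes F_\theta\|+O(\fm_k(S)/t).
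\]
Conversely, the cone of $C^a\to C^{a'}$ is a shifted trivial bundle of dimension $a'-a$. For two fixed angles that differ modulo $\Z$, this dimension is a fixed multiple of $1/t$. So the trivial bundle, and $K$ with weight $t$, can both be built from the two corresponding $C_\theta$ with bounded weights. Since $d\geq k$, we obtain
\[
\fm_k(S)=O\Big(\sum_{\text{corners}}\|S\otimes F_\theta\|\Big).
\]
For $\theta$ in the interior of the box, $\prod_j(\cos\pi\theta_j+y\sin\pi\theta_j)$ is a combination, with positive coefficients, of the same products at the corners. For $t\gg0$, \eqref{eq:pencil} thus gives $\im(e^{-i\pi\phi}Z_{k,P}(S))\geq\fm_k(S)/\kappa$ at $\phi=\phi_1-\delta$ and at $\phi=\phi_2-1+\delta$. Both claims follow.
\end{proof}

\section{Separation theorem}\label{sec:sep}
\begin{Prop}\label{prop:sep}
For every $l$ there is $c_0$ with the following property. Let $G=V_m\otimes G_1\otimes\dots\otimes G_l$, where $m\in\Z$ and each $G_j$ is $K$ or a Steiner bundle. Let $S\in\Db(X)$ have cohomology sheaves in degrees $[-n,0]$, and assume $h^0(S\otimes G)>0$. Then there is a morphism $I\to S$ in $\Db(X)$ such that:
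\begin{enumerate}[(1)]
\item the induced map on $H^0(-\otimes G)$ has positive rank;
\item the induced map on $H^i(-\otimes G\otimes V_{m'})$ has rank zero for all $i>0$ and $m'\geq c_0$.
\end{enumerate}
\end{Prop}

The proof starts with a map to $S$ from a Banach complex, given by a cohomology class. We attach cells to this complex until its fibres have finite-dimensional cohomology in a long range of degrees. Throughout, we preserve a property, called tameness, that will imply (2).

Put $U_0=G_0=V_m$. For $j\geq1$, put $U_j=G_j$ if $G_j$ is a Steiner bundle, and $U_j=C^a$ with $a<1$ if $G_j=K$. Let $\iota\colon U_j\to G_j$ be the natural map, and set
\[
F=\bigotimes_jU_j,\qquad\tF=\bigotimes_j(U_j\oplus G_j).
\]
For $a$ close to $1$, the map $H^0(S\otimes F)\to H^0(S\otimes G)$ has positive rank. Fix a cocycle $\xi\in\Gamma^0(S\otimes F)$ whose image generates a submodule of positive dimension.

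The coefficient algebra is $\bM=R_m\vot M\vot\cdots\vot M$. We call its factors the \emph{legs}, numbered $0,\dots,l$. Fix the exponent $Q=4n+4l+8$.

\subsection{An algebra of operators}
On $L^2(M)$, elements of $M$ act on the left. Write $\rho(a)z=za$ and $\se z=\tau(z)1$. Let $r_\nu$ be the projection onto the reduced words ending with $g_\nu$. It commutes with $R'$. Putting $\partial_\nu\alpha=g_\nu^{-1}[\alpha,g_\nu]$, we have
\begin{equation}\label{eq:dual}
\partial_\nu r_\nu=\se,\qquad\partial_{\nu'}r_\nu=0\quad\text{for }\nu'\neq\nu.
\end{equation}
Indeed, left multiplication by $g_{\nu'}$ changes the last letter only of the words $1$ and $g_{\nu'}^{-1}$.

We need a Banach $*$-algebra $A\subset M$ on which the $r_\nu$ are bounded and over which the $U_j$ split locally. By Lemma \ref{lem:bundle}, the splitting at a point comes from inverting a matrix over the algebra generated by $R'$ and the $g_\nu^{\pm1}$. A Neumann series extends it to a neighbourhood, so finitely many such inverses suffice.

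Take as \emph{letters} the elements $z\in R'$, with weight $\|z\|$. Take as further letters the $g_\nu^{\pm1}$, the entries of the chosen inverses, and their adjoints, each with weight twice its norm. Let $A$ consist of the sums of words whose weights are summable, with the quotient norm. For each further letter $z$, the commutator $[r_\nu,z]$ has finite rank and takes values in $A$. We also have
\[
r_\nu(z_1\cdots z_k)=\sum_iz_1\cdots z_{i-1}[r_\nu,z_i](z_{i+1}\cdots z_k).
\]
The factor two in the weights bounds this sum by a geometric series. So $r_\nu$ is bounded on $A$.

Below, a \emph{span} consists of absolutely convergent sums and carries the quotient norm. Let $\cN$ be the span of the operators $\rho(a)\se\rho(b)$, and $\cT$ the span of the operators $\rho(a)$ and $\rho(a)r_\nu\rho(b)$, for $a,b\in A$. Then $\cN$ is stable under composition on either side with $A$, $\cN$ and $\cT$.

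The space $\cT$ is an algebra. To see this, let $\alpha$ be a product of two of its elements. All $\partial_\nu\alpha$ lie in $\cN$. By \eqref{eq:dual}, we can subtract an element of $\cT$ so that the difference commutes with $M$. The difference is then $\rho(a)$, where $a\in A$ is its value at $1$.

In leg $0$ we use the same definitions, with $A=R_m$ and no operators $r_\nu$. Let $\bA\subset\bM$ be the span of the elementary tensors with factors in these algebras $A$. From now on $F$, $G$, $\tF$ and $F^\vee$ have coefficients in $\bA$ unless stated otherwise. We pair $F^\vee$ with $F$ by the trace.

For $J\subset\{0,\dots,l\}$, define three Banach spaces of operators.
\begin{itemize}
\item $\Op_J$ is the span of the $\bigotimes_j\beta_j$, with $\beta_j\in\cN$ for $j\in J$ and $\beta_j\in\cT$ for $j\notin J$.
\item $\Op_J^+$ is the span of the $\alpha\rho(u)\beta$, with $u\in L^Q(\bM)$, $\alpha\in\Op_{J'}$, $\beta\in\Op_{J''}$ and $J'\cup J''=J$.
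\item $\Op_J^R$ is the span of the $\rho(u)\beta$, with $u\in\bM\vot R$ and $\beta\in\Op_J$.
\end{itemize}
By Lemma \ref{lem:cotlar}, they map $L^q(\bM)$ boundedly to $L^q(\bM)$, $L^{q'}(\bM)$ and $L^q(\bM\vot R)$ respectively. Here $q<\infty$ and $1/q'=1/q+1/Q\leq\frac12$.

\begin{Lem}\label{lem:split}
Let $j\notin J$ and $j\geq1$. In each of the three families, the map $(\partial_\nu)_\nu\colon\Op_J\to\Op_{J\cup\{j\}}^{\oplus2N}$ taken in leg $j$ has a bounded right inverse. This inverse commutes with the maps $\partial_\nu$, with their right inverses, and with left multiplications, in the other legs.
\end{Lem}
\begin{proof}
Consider operators that commute with $R'$ in leg $j$, have prescribed $\partial_\nu$, and kill the tensors whose $j$-th factor is $1$. There is at most one such operator, since its values on words are determined recursively. This uniqueness gives linearity and the compatibilities. It remains to construct the operator, with a bound, for each generator.

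For $\rho(a)\se\rho(b)$ in position $\nu$, the operator is $\rho(a)r_\nu\rho(b)-\rho(r_\nu(b)a)$. This settles $\Op$ and $\Op^R$.

For $\Op^+$, let $\beta^{\mathrm{tr}}$ denote the transpose with respect to $\tau(zz')$. In leg $j$ we have
\begin{align*}
\rho(a)\se\rho(b)\,\rho(z)\,\beta_j&=\rho(a)\,\se\,\rho\big(\beta_j^{\mathrm{tr}}(zb)\big),\\
\alpha_j\,\rho(z)\,\rho(a)\se\rho(b)&=\rho\big(\alpha_j(az)\big)\,\se\,\rho(b).
\end{align*}
By Lemma \ref{lem:cotlar}, the maps $z\mapsto\beta_j^{\mathrm{tr}}(zb)$ and $z\mapsto\alpha_j(az)$, tensored with the identity of the other legs, are bounded on $L^Q(\bM)$. So after changing $u$, we may assume that $(\alpha_j,\beta_j)$ is $(\rho(a)\se,1)$ or $(1,\se\rho(b))$. Now replace $\se$ by $r_\nu$ and subtract the correction term above. The correction again amounts to a bounded change of $u$.
\end{proof}

For one leg, form the complex $\mathcal Hom(U_j,U_j\oplus G_j)$ with matrix entries in $\cN$. Add two summands $\cT\cdot\id$ and $\cT\cdot\iota$ in degree zero. They are trivial bundles, because $\cT$ commutes with $R'$. Their differential is the commutator with $s$, which has entries in $\cN$.

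Let $\cE$ be the tensor product of these complexes over all legs. In it, we use $\Op_J$ as the space of coefficients of a summand that has entries in $\cN$ exactly in the legs $J$. Then $\cE$ is a complex of algebras acting on $\tF$, and rank one operators define a map $\tF\hot F^\vee\to\cE$. Adjoin a unit by setting $\hE=\cE\oplus\rho(\bA)$.

Using $\Op^+$ in place of $\Op$ gives a left $\hE$-module $\cE^+$, with a natural map $\cE\to\cE^+$. Using $\Op^R$ and tensoring with an $R$-bundle $B$ gives a complex $\cE(B)$ of right $(\bM\vot R)$-modules, functorial in $B$.

\begin{Def}
A Banach complex is \emph{$e$-bounded} if it is homotopy equivalent to an iterated extension of objects $B[i]$ with $i\geq0$. Here each $B$ must be a holomorphic bundle that is trivial on our cover, with transition functions of norm at most $e$.
\end{Def}

The cone of a map between $e$-bounded complexes is $e$-bounded, and the bounds multiply under $\hot$. By Lemma \ref{lem:serre}, the twist of an $e$-bounded complex by an $m$-bundle has $H^{>0}=0$ for $m\geq m_0(e)$. The next lemma is the source of the uniformity in Proposition \ref{prop:sep}.

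\begin{Lem}\label{lem:bounded}
The complexes $\cE$, $\hE$ and $\cE^+$ are $e_0$-bounded, where $e_0$ depends only on $l$. If $B$ is an $m$-bundle over $R$, the same holds for $\cE(B)$ apart from the factors $f_{ij}^m$.
\end{Lem}
\begin{proof}
In each leg, the summands $\cT$ and the terms of degree one form a subcomplex. The quotient consists of $j$-bundles with $|j|\leq1$, in degrees $-1$ and $0$.

Use Lemma \ref{lem:split} to split the summands $\cT$. The differential of the subcomplex becomes $(\sigma_{(i,\mu)})\mapsto(\sum_\mu v_\mu g_{(i,\mu)}\sigma_{(i,\mu)})_i$, restricted to $p_aM^2$. It is locally split surjective, since some $v_\mu$ is invertible.

Its kernel is the sum of a trivial bundle and bundles associated with the fixed bundle $\ker(\cO_X\otimes R_1^N\to V)$. Since $R_1$ acts contractively on all coefficient spaces, their transition functions have a fixed bound. By Lemma \ref{lem:split}, these reductions can be made in all legs at once.
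\end{proof}

\subsection{Tame morphisms}
Write $\tF_q=\tF(L^q(\bM))$, and let $T$ be a Banach complex. Since $\cE$ contains the rank one operators, every $\cE$-linear map $\tF\hot T\to\tF_q\otimes S$ has the form $\id\otimes\gamma$ for a unique $\gamma\colon T\to S$.

\begin{Def}
A morphism $\gamma\colon T\to S$ is \emph{$(e,q)$-tame} if $\id\otimes\gamma$ factors into $\hE$-linear morphisms
\[
\tF\hot T\xrightarrow{\psi}Y\longrightarrow\tF_q\otimes S,
\]
where $Y$ is an $e$-bounded complex of $\hE$-modules.
\end{Def}

\begin{Lem}\label{lem:rel}
For each $e$ there is $e'$, depending only on $e$ and $l$, with the following property. Let $\gamma\colon T\to S$ be $(e,q)$-tame, with $1/q'=1/q+1/Q\leq\frac12$. Let $T'\to T$ be a morphism from a complex of amplitude $\leq b$. Then there are a holomorphic bundle $B$ whose fibres are $\ell^1$-spaces, and a morphism $B[-b]\to T'$, such that:
\begin{enumerate}[(1)]
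\item the image of $B(x)$ in $H^b(T'(x))$ has finite codimension for every $x$;
\item $\gamma$ extends to an $(e',q')$-tame morphism on $\Cone(B[-b]\to T)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Condition (1) is open in $x$. We achieve it at one point $x$. The construction can then be carried out for finitely many points at once, by taking direct sums.

\medskip\noindent\textbf{Step 1}: We enlarge $Y$. Put
\[
Y_1=\Cone\big(\cE\hot Y\to(\cE^+\hot Y)\oplus Y\big),
\]
where the map is the natural one minus the action. Then $Y_1$ is bounded in terms of $e$ and $l$, and it maps $\hE$-linearly to $\tF_{q'}\otimes S$.

Let $\Xi=F(\bM)\hot F^\vee\hot F\hot T'$, and define
\[
\psi_1\colon\Xi\to\cE^+\hot Y\subset Y_1,\qquad u\otimes f^*\otimes f\otimes z\mapsto(u\otimes f^*)\otimes\psi(f\otimes z).
\]
Let $\mathrm{ctr}\colon F^\vee\hot\Xi\to T'$ contract both pairs. For $f_1\otimes f_1^*\in\tF\hot F^\vee$, we have $(f_1\otimes f_1^*)(u\otimes f^*)=\langle f_1^*,u\rangle f_1\otimes f^*$, which lies in $\cE$. By the definition of $Y_1$, we obtain an $\hE$-linear homotopy
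\begin{equation}\label{eq:corner}
(f_1\otimes f_1^*)\cdot\psi_1(\zeta)\ \simeq\ \psi\big(f_1\otimes\mathrm{ctr}(f_1^*\otimes\zeta)\big)
\end{equation}
of morphisms $\tF\hot F^\vee\hot\Xi\to Y_1$.

\medskip\noindent\textbf{Step 2}: We find a linear map to a module of finite dimension. For an $R$-bundle $B$, let $\Xi(B)$ be $\Xi$ with $F(\bM)$ replaced by the $(\bM\vot R)$-complex $F\otimes B$. Put $Y(B)=\cE(B)\hot Y$. Let $S(B)$ be $\tF\otimes B\otimes S$ with coefficients in $L^q(\bM\vot R)$. The formula for $\psi_1$ and the action on $\tF_q\otimes S$ give $(\bM\vot R)$-linear maps
\[
\Xi(B)\to Y(B)\to S(B),
\]
natural in $B$.

By Lemmas \ref{lem:serre} and \ref{lem:bounded}, there is $m_1$, depending only on $e$ and $l$, such that $H^{>0}(Y(B))=0$ for all $j$-bundles $B$ with $j\geq m_1-d_0$. Take $\bW\to W$ from Lemma \ref{lem:res}(2) and tensor it with $V_{m_1}$, keeping the notation. The complex $\Xi$ has amplitude $\leq b$. So we can choose the degree of $W$ large enough that both maps
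\begin{equation}\label{eq:gen}
H^b(\Xi(\bW))\to H^b(\Xi(W))\to H^b(\Xi(W)(x))
\end{equation}
are surjective. The degrees of the bundles $\bW^j$ stay within $d_0$ of $m_1$.

Let $\Gamma_Y$ and $\Gamma_S$ be the total complexes of the termwise truncations $\tau^{\leq0}\Gamma(Y(\bW^j))$ and $\tau^{\leq0}\Gamma(S(\bW^j))$. The inclusion $\Gamma_Y\to\Gamma(Y(\bW))$ is a quasi-isomorphism. We thus get a $(\bM\vot R)$-linear map
\begin{equation}\label{eq:fin}
H^b(\Xi(\bW))\to H^b(\Gamma_S).
\end{equation}
By Lemma \ref{lem:perf}, its target has finite dimension, say $d_1$.

\medskip\noindent\textbf{Step 3}: We kill the kernel of \eqref{eq:fin}. Let $\Omega$ be the Banach space of tuples consisting of:
\begin{itemize}
\item cocycles $\zeta\in\Gamma^b(\Xi(\bW))$ and $\eta\in\Gamma_Y^b$;
\item a primitive in $\Gamma(Y(\bW))$ of the difference between the image of $\zeta$ and $\eta$;
\item a primitive $\eta'\in\Gamma_S^{b-1}$ of the image of $\eta$.
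\end{itemize}
Every class in the kernel of \eqref{eq:fin} comes from $\Omega$. Let $\bW^\vee$ be the dual complex of $R$-bundles, paired with $\bW$ by the trace of $R$. The pairing turns these data into morphisms
\[
\zeta\colon\bW^\vee[-b]\hot\Omega\to\Xi,\qquad\eta\colon\bW^\vee[-b]\hot\Omega\to Y_1,
\]
together with a homotopy $\psi_1\zeta\simeq\eta$ and a null-homotopy $\eta'$ of the image of $\eta$ in $\tF_{q'}\otimes S$.

Because of the truncations, $\eta$ vanishes on the terms of degree $\geq1$, and $\eta'$ on those of degree $\geq2$. So both are defined on the quotient complex $E$ formed by the terms of degree $\leq1$. Put
\[
Y'=\Cone(\hE\hot E\to Y_1).
\]
The complex $E[1]$ lies in degrees $\leq0$, so $Y'$ is $e'$-bounded for some $e'$ depending only on $e$ and $l$. The homotopy $\eta'$ extends the map $Y_1\to\tF_{q'}\otimes S$ to $Y'$, and $\psi_1\zeta$ is null-homotopic in $Y'$.

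Define
\[
w=\mathrm{ctr}\circ(\id\otimes\zeta)\colon F^\vee\hot W^\vee[-b]\hot\Omega\to T'.
\]
By \eqref{eq:corner}, the morphism $\psi\circ(\id\otimes w)$ is $\hE$-linearly null-homotopic in $Y'$.

The source of $w$ has amplitude $\leq b$. By Lemma \ref{lem:serre}, it receives a morphism from some $B[-b]$ that is onto on $H^b$ at $x$. Here $B$ is a sufficiently negative bundle with fibre $\ell^1(\Pi\times\Sigma)$, for a large set $\Sigma$. The null-homotopy extends $\psi$ to $\tF\hot\Cone(B[-b]\to T)$. This proves (2).

\medskip\noindent\textbf{Step 4}: We prove (1) at $x$. Choose $f\in H^0(F(x))$ and $f^*\in H^0(F^\vee(x))$ with $\langle f^*,f\rangle=1$. The module $f\bM$ has some dimension $d_2>0$.

Let $z_1,\dots,z_L\in H^b(T'(x))$ be linearly independent, with $Ld_2>d_1$. By \eqref{eq:gen}, there are classes $\zeta_i$ with values $(f\otimes1)\otimes f^*\otimes f\otimes z_i$ at $x$.

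The tuples $(u_i)\in(\bM\vot R)^L$ for which \eqref{eq:fin} kills $\sum\zeta_iu_i$ form a module of dimension at least $L-d_1$. Those with all $(f\otimes1)u_i=0$ form a module of dimension $L-Ld_2$. So there is a tuple of the first kind with some $(f\otimes1)u_i\neq0$. Choose $\lambda\in H^0(F^\vee(x))\otimes W^\vee(x)$ that does not vanish on this element.

Then $\sum_i\lambda((f\otimes1)u_i)z_i$ is a nonzero vector in the image of $w$. The image therefore meets every $L$-dimensional subspace, so its codimension is less than $L$.
\end{proof}

\begin{Lem}\label{lem:coh}
Let $T'$ be built by cones from finite rank complexes and from holomorphic bundles whose fibres are summands of $\ell^1$-spaces. Assume that $T'$ has amplitude $\leq b$ and that $\dim_\C H^b(T'(x))<\infty$ for all $x$. Then $\cF=\cH^b(T')$ is coherent, and there is a triangle $T''\to T'\to\cF[-b]$ in which $T''$ has amplitude $\leq b-1$.
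\end{Lem}
\begin{proof}
Near $x$, cancel a split summand in the top two degrees. Then $T'$ becomes a holomorphic complex ending in $\cO(\Lambda)\to\cO^r$, whose last map vanishes at $x$.

On a smaller polydisc, a bounded family of sections of a coherent sheaf lifts to a bounded family along any surjection of coherent sheaves. This follows from the open mapping theorem. Since the fibres are summands of $\ell^1$-spaces, the terms of the complex are therefore locally projective with respect to such surjections.

The images of the constant sections of $\cO(\Lambda)$ generate a coherent subsheaf of $\cO^r$, by the noetherian property. By the lifting property, this subsheaf is the whole image. So $\cF$ is coherent.

The lifting property also gives local maps from $T'$ to a free resolution of $\cF[-b]$. They are unique up to homotopy, and the $\mathcal Hom$ complex has no cohomology sheaves in negative degrees. So they glue.

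On the fibre at $x$, the resulting map is bijective on $H^b$ and surjective onto $\mathrm{Tor}_1(\cF,\cO_x)$ in degree $b-1$. Thus $T''(x)$ is exact in degrees $\geq b$. It splits there because its terms are projective Banach spaces.
\end{proof}

\subsection{Construction of the coherent complex}
\begin{proof}[Proof of Proposition \ref{prop:sep}]
Let $T^\circ$ be $F^\vee$ with coefficients in $L^Q(\bM)$. Pairing with $\xi$ gives a morphism $T^\circ\to S$. It is $(e_0,Q/2)$-tame: take $Y=\cE^+$, send $f\otimes u$ to the corresponding rank one operator, and evaluate operators on $\xi$.

We first replace $T^\circ$ by a complex with $\ell^1$ fibres. The complex $F$ is defined over the twisted $\ell^1$-algebra of the monoid generated by the group elements and the projections used. Resolve $L^Q(\bM)$ by $\ell^1$-sums of copies of this algebra, and cut the resolution off at a length much greater than $n+l$. Taking $F^\vee$ with these coefficients gives $T_l\to T^\circ$. The complex $T_l$ lies in degrees $\leq l$, and $T_l\to S$ is $(e_0,Q/2)$-tame.

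By descending induction on $b$, we construct triangles
\[
T'_b\to T_b\to I_b
\]
and tame morphisms $T_b\to S$ that extend one another. Here $T'_b$ has amplitude $\leq b$ and $I_b\in\Db(X)$. Start with $T'_l=T_l$ and $I_l=0$.

Given stage $b$, apply Lemma \ref{lem:rel} and put $T_{b-1}=\Cone(B[-b]\to T_b)$. Apply Lemma \ref{lem:coh} to $\Cone(B[-b]\to T'_b)$, and call the resulting complex of amplitude $\leq b-1$ the new $T'_{b-1}$. Then $I_{b-1}$ is an extension of $I_b$ by $\cF[-b]$, so it lies in $\Db(X)$.

Stop at $b=-2n-l-2$, and write the last triangle as $T'\to T\to I$. By the choice of $Q$, the morphism $T\to S$ is $(e,2)$-tame, where $e$ depends only on $l$. Since $S$ has a model in degrees $\geq-2n$, the map $T'\to S$ is null-homotopic. So $T\to S$ factors through a morphism $I\to S$.

\medskip\noindent(1) Let $Q^*$ be the exponent conjugate to $Q$. By the Hahn--Banach theorem, the dual of our resolution is a resolution of $L^{Q^*}(\bM)$ up to the chosen length. Both $I$ and $S$ have models in degrees $\geq-3n-l-2$. By Lemma \ref{lem:perf}, the morphism $T_l\to I$ is therefore a class in $H^0(I\otimes F(L^{Q^*}(\bM)))$, and this class maps to $\xi$. The choice of $\xi$ gives (1).

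\medskip\noindent(2) Take $c_0=m_0(e)$, and let $m'\geq c_0$. Put $A'=\bA\hot R_{m'}$. Let $\Gamma_2$ be the complex of global forms of $S\otimes G\otimes V_{m'}$ with $L^2$-coefficients. The $A'$-linear map
\[
\Gamma(G\hot T\hot V_{m'})\to\tau^{>0}\Gamma_2
\]
factors through $\Gamma(Y\hot V_{m'})$, which has no positive cohomology. So it vanishes in the derived category of $A'$-modules.

The complex $\Gamma(G\hot T'\hot V_{m'})$ has cohomology only in negative degrees. Hence the corresponding map for $I$ vanishes as well. Now apply Lemma \ref{lem:perf} over $A'$ and extend scalars to $\bM\vot R_{m'}$. It follows that $H^i(I\otimes G\otimes V_{m'})\to H^i(\Gamma_2)$ is zero for $i>0$, with von Neumann coefficients on the left. This is (2).
\end{proof}

\section{Iterated tilting}\label{sec:tilt}
\subsection{Stability conditions on the quotient categories}
We use Bridgeland's deformation argument in the following form.

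\begin{Lem}[{\cite[Section 7]{Bri07}}]\label{lem:bri}
Let $\cQ$ be a slicing of a triangulated category, $Z$ a homomorphism from its Grothendieck group to $\C$, and $0<\epsilon<\frac1{20}$. Assume that $|Z|$ is bounded below by a positive constant on the nonzero objects of the slices. Assume also that for $0\neq S\in\cQ(\phi)$, the phase of $Z(S)$ differs from $\phi$ by less than $\epsilon$. Then there is a locally finite stability condition $(\cP,Z)$ with $d(\cP,\cQ)\leq\epsilon$.
\end{Lem}

In \cite[Theorem 7.1]{Bri07}, the slicing $\cQ$ comes with a central charge of its own. That charge enters the proof only through the phase estimate assumed here. The other input is that the categories $\cQ((\phi-\frac15,\phi+\frac15))$ have finite length, and this follows from the lower bound on $|Z|$.

\begin{Prop}\label{prop:ind}
Let $0\leq k\leq n$, let $P$ be stable of degree $>k$, and let $0<\epsilon<1$. There are $c$ and $\kappa$ such that, for $t\gg0$, the category $\cD_k$ has a locally finite stability condition $(\cP,Z_{k,P})$ with the following properties.
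\begin{enumerate}[(1)]
\item Let $\phi$ be admissible, with $F_{\theta(\phi)}$ defined. Then objects of $\cP(>\phi+\epsilon)$ are above $\phi$, and objects of $\cP(\leq\phi-\epsilon)$ are below $\phi$.
\item Every semistable $S$ satisfies $\fm_k(S)\leq\kappa|Z_{k,P}(S)|$.
\item The heart $\cP((\frac12,\frac32])$ is the image of a heart $\cA_k\subset\Db(X)$ that contains $\Coh_{n-k}$ and is obtained from $\Coh(X)$ by $k$ tilts. Its objects have cohomology sheaves in degrees $[-k,0]$.
\end{enumerate}
\end{Prop}
\begin{proof}
For $k=0$, give all sheaves phase $1$ and apply Lemma \ref{lem:asym}. Now let $k\geq1$, and put $p=n-k$ and $\delta=\epsilon/100$. Choose increasing admissible phases $\phi_i$, $i\in\Z$, with gaps less than $\delta$. We require $\phi_0<0<\phi_1$ and $\phi_{i+N'}=\phi_i+1$ for some $N'$.

We have $\theta(0)=(\theta^\circ,\frac12)$. By Lemma \ref{lem:poly}, there is a stable $P'$ of degree $\deg P-1$ whose path $\theta'$ satisfies $\theta'(\frac12)=\theta^\circ$. Choose a small $\eta>0$ such that $\frac12\pm\eta$ are admissible for $P'$ and
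\begin{equation}\label{eq:eta}
\theta(\phi_1)\leq\big(\theta'(\tfrac12+\eta),\tfrac12\big),\qquad\big(\theta'(\tfrac12-\eta),\tfrac12\big)\leq\theta(\phi_0).
\end{equation}
Apply the induction hypothesis to $(k-1,P',\eta/2)$. This gives a stability condition $(\cP',Z')$, a constant $c$, and a heart $\cA=\cA_{k-1}$.

The kernel of the exact functor $\cA\to\cP'((\frac12,\frac32])$ is $\Coh_p$, so this is a Serre subcategory of $\cA$. Note also that the test object of level $k-1$ at $\theta'$ is the test object of level $k$ at $(\theta',\frac12)$, up to its weight.

\medskip\noindent\textbf{Step 1}: We compare $\cA$ with the tests of level $k$.

Let $S\in\cA$. At level $k-1$, the object $S[-1]$ is below $\frac12+\eta$. By Lemma \ref{lem:asym}(2), we have $\cH^j(\DD S)\in\Coh_p$ for $j\geq-p$. So the object $S_p=\DD\tau^{\geq-p}\DD S$ has support of dimension at most $p$. For $\cF\in\Coh_p$ and $i\geq0$,
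\[
\Hom(\cF[i],S_p)=\Hom(\cF[i],S).
\]
The right side vanishes for $i>0$, so $S_p$ lies in degrees $\geq0$. It follows that the image of $\cH^0(S_p)\to S$ is the maximal subobject of $S$ in $\Coh_p$. It also follows that
\begin{equation}\label{eq:depth}
\cH^j(\DD S)\in\Coh_{p-1}\qquad\text{for }j>-p.
\end{equation}
If that maximal subobject is zero, then \eqref{eq:depth} holds for $j=-p$ as well.

Because these maximal subobjects exist, the preimage in $\cA$ of a torsion class in $\cA/\Coh_p$ or $\cA/\Coh_{p-1}$ is a torsion class. Let $\cU\subset\cA$ consist of the objects with image in $\cP'(>\frac12+\frac\eta2)$. Let $\cL$ be the corresponding torsion-free class.

At level $k-1$, the objects of $\cA$ are above $\frac12-\eta$, and those of $\cA[-1]$ and $\cL$ are below $\frac12+\eta$. Apply Lemma \ref{lem:mono} to \eqref{eq:eta}. Its extra assumptions hold by Lemma \ref{lem:asym} and \eqref{eq:depth}. At level $k$ we obtain:
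\begin{equation}\label{eq:sandwich}
\cA\text{ is above }\phi_0,\qquad\cA[-1]\text{ and }\cL\text{ are below }\phi_1.
\end{equation}
In particular, for $1\leq i\leq N'$, $\theta=\theta(\phi_i)$ and $S\in\cA$,
\begin{equation}\label{eq:van}
h_\theta^{\geq2}(S,m)=0\ \text{ for }m\geq c,\qquad h^{<0}_\theta(S,m)=0\ \text{ for }m\leq-c.
\end{equation}

\medskip\noindent\textbf{Step 2}: We construct torsion classes.

For $1\leq i\leq N'$, let $\cT_i$ consist of the objects of $\cU$ that are above $\phi_i$. By \eqref{eq:van}, it is closed under quotients and extensions. It contains $\Coh_p$ by Lemma \ref{lem:asym}, and $\cT_i\supset\cT_{i+1}$ by Lemma \ref{lem:mono}.

The additive function $\im(e^{-i\pi(1/2+\eta/4)}Z')$ vanishes on $\Coh_p$. By (2) at level $k-1$ and \eqref{eq:gap}, it is bounded below by a positive constant on the rest of $\cU$. Consider a monotone chain of $\cU$-subobjects of a fixed object. All of them lie in its maximal $\cU$-subobject, so all but finitely many successive quotients lie in $\Coh_p$.

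Since maximal subobjects in $\Coh_p$ exist and are noetherian, increasing chains terminate. So $\cT_i$ is a torsion class.

\medskip\noindent\textbf{Step 3}: We show that every $S\in\cA$ with no nonzero subobject in $\cT_i$ is below $\phi_i$, with the constant $c+c_0$.

Put $\theta=\theta(\phi_i)$. By \eqref{eq:van}, only $h^0$ is in question. Suppose $h^0_\theta(S,m)>0$ for some $m\leq-c-c_0$. Call a subobject $S'\subset S$ \emph{active} if $h^0_\theta(S',m)>0$. By \eqref{eq:sandwich}, the $\cU$-part of an active subobject is active. By the chain condition of Step 2, there is an active $S_1\in\cU$ such that $S_1/S_2\in\Coh_p$ for every active $S_2\subset S_1$.

Apply Proposition \ref{prop:sep} to $S_1$ and $F_\theta\otimes V_m$. This gives $I\to S_1$ with positive rank on $H^0$ at the twist $m$, and rank zero on $H^1$ at all twists $\geq c$. By \eqref{eq:van}, both properties persist when we replace $I$ by its truncation in degrees $\leq0$ with respect to $\cA$.

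Let $S_2$ be the image of $H^0_\cA(I)\to S_1$. It is active, so $S_1/S_2\in\Coh_p$. The cone of $I\to S_1$ is thus an extension of this sheaf by an object of $\cA[\geq1]$. By \eqref{eq:van} and Lemma \ref{lem:asym}, the cone has $h^1_\theta=0$ at all twists $\geq c$.

At these twists, the map on $H^1$ therefore has both rank zero and a cokernel of dimension zero. So $0\neq S_1\in\cT_i$, which is a contradiction.

\medskip\noindent\textbf{Step 4}: We pass to a stability condition.

Put $\cT_0=\cA$ and $\cT_{N'+1}=0$. The image of $\cA$ in $\cD_k$ is a heart, equal to $\cA/\Coh_{p-1}$, and the torsion pairs descend to it. They define a slicing $\cQ$ whose slices in $(0,1]$ are the images of $\cT_i\cap\cT_{i+1}^\perp$, for $0\leq i\leq N'$. We give the $i$-th slice the phase $\phi_i$ if $i\geq1$, and the phase $\phi_1/2$ if $i=0$.

By \eqref{eq:sandwich} and Step 3, the $i$-th slice is above $\phi_i$ and below $\phi_{i+1}$. The constant $c+c_0$ is independent of $t$, so Lemma \ref{lem:num} applies. Together with \eqref{eq:gap} and Lemma \ref{lem:bri}, it gives a locally finite stability condition $(\cP,Z_{k,P})$ with $d(\cP,\cQ)\leq2\delta$.

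Property (1) now follows from Lemma \ref{lem:mono}. Property (2) follows from Lemma \ref{lem:num} and the subadditivity of $\fm_k$. For (3), tilt $\cA$ at the preimage of $\cP(>\frac12)$. This is a torsion class by Step 1, and it contains $\cT_{N'}\supset\Coh_p$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $\omega$ by a multiple only rescales $t$. By Lemma \ref{lem:poly}, there is a stable $P$ of degree $>n$ with $P\equiv-e^{-iy}$ modulo $y^{n+1}$. Since $e^{-it\omega}=(1+x)^{-it}$,
\[
|Z_t(S)-Z_{n,P}(S)|\leq\sum_{j=1}^nO(t^{j-1})\,|\chi(S\otimes K^{\otimes j})|=O(\fm_n(S)/t).
\]
So we may use $Z_t$ in place of $Z_{n,P}$ in Step 4 of the proof of Proposition \ref{prop:ind} for $k=n$. This gives $\sigma_t$, property (4), and the bound
\begin{equation}\label{eq:mass}
\fm_n(S)\leq\kappa|Z_t(S)|\qquad\text{for semistable }S,
\end{equation}
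with $\kappa$ independent of $t$. Writing $\omega^j$ as a polynomial in $x$ gives (2).

Let $G$ be any $R$-complex. By Lemma \ref{lem:res}(1) and \eqref{eq:twist},
\begin{equation}\label{eq:hom}
\|S\otimes G\|\leq\kappa_G\,\fm_n(S).
\end{equation}
Taking $G=E^\vee$ gives (3).

Finally, $\cO_x$ lies in $\cQ(\phi_{N'})$, so its stable factors have phases close to $1$. Since $Z_t(\cO_x)=-1$, each factor has $|Z_t|\leq2$. For $t\gg0$, \eqref{eq:gap} and \eqref{eq:mass} force the factors to have zero-dimensional support. They lie in $\cA_n$, so they are sheaves of finite length. As $\cO_x$ has length one, it is stable. This proves (1).
\end{proof}

\begin{Rem}[Support property]\label{rem:support}
By \eqref{eq:mass} and \eqref{eq:hom}, every functional $\chi(-\otimes G)$ is bounded by a multiple of $|Z_t|$ on semistable objects. For rational $\omega$, this is the support property for the numerical Grothendieck group, as in \cite{Che26}.

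On a torus, we may take for $G$ the bundles $V_1$ attached to all K\"ahler classes. Their Chern characters span $\bigoplus_pH^{p,p}(X)$. So $\sigma_t$ has the support property for the lattice of Chern characters.
\end{Rem}

\appendix
\section{Basic algebra: free groups and stable polynomials}\label{sec:app}
\subsection{The free Hilbert transform}
The next lemma is the Cotlar argument of \cite{MR17}. We include it because our group algebras are twisted.

\begin{Lem}\label{lem:cotlar}
For $2\leq q<\infty$, the operators $r_\nu\otimes\id$ and $r_\nu^{\mathrm{tr}}\otimes\id$ are bounded on $L^q(M\vot R)$.
\end{Lem}
\begin{proof}
Write $r$ and $r^\sharp$ for these operators, and put $\mathbb E=\tau\otimes\id$. Then $r^\sharp(z)=r(z^*)^*$ is the projection onto the words beginning with $g_\nu^{-1}$. We claim that
\[
r(z)^*r(w)=r(r(z)^*w)+r^\sharp(z^*r(w))-rr^\sharp(z^*w)+\mathbb E(r(z)^*r(w)).
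\]
It suffices to check this on group elements.

Suppose $z^{-1}w\notin\Pi*\Z$. Then cancellation leaves a letter of $\mathbb F$ in $z$ or in $w$. In the first case, $r^\sharp$ fixes $z^{-1}w$ exactly when $r$ fixes $z$. In the second, $r$ fixes $z^{-1}w$ exactly when it fixes $w$. Either statement gives the identity. If $z^{-1}w\in\Pi*\Z$, the first three terms on the right vanish, and the left side can be nonzero only for $z=w$.

Moreover, $\mathbb E(r(z)^*r(z))\leq\mathbb E(z^*z)$. If $r$ has norm $c_q$ on $L^q$, we obtain
\[
\|r(z)\|_{2q}^2\leq2c_q\|r(z)\|_{2q}\|z\|_{2q}+(c_q^2+1)\|z\|_{2q}^2.
\]
Start from $c_2=1$, double the exponent repeatedly, and interpolate.
\end{proof}

\subsection{Pencils of real-rooted polynomials}
For $\theta\in\R^d$, put $p_\theta(y)=\prod_j(\cos\pi\theta_j+y\sin\pi\theta_j)$. Parts (1) and (2) below restate the Hermite--Biehler theorem in angular coordinates. Compare \cite[Appendix C]{Li25}.

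\begin{Lem}\label{lem:poly}
\begin{enumerate}[(1)]
\item Let $P$ be stable of degree $d\geq1$. There is a decreasing homeomorphism $\vartheta$ of $\R$, with $\vartheta(1)=-\frac12$ and $\vartheta(\phi-d)=\vartheta(\phi)+1$, that has the following property. With $\theta_j(\phi)=\vartheta(\phi-j+1)$, the polynomial $\im(e^{-i\pi\phi}P)$ is a positive multiple of $p_{\theta(\phi)}$.
\item Every tuple $-\frac12<\theta_1<\dots<\theta_d<\frac12$ equals $\theta(\frac12)$ for some stable $P$ of degree $d$.
\item There is a stable $P$ of degree $>n$ with $P\equiv-e^{-iy}$ modulo $y^{n+1}$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Write $P=-\prod(1-w_jy)$ with $\im w_j>0$. Let $\pi a(\psi)$ be the continuous argument of $-\prod(\cos\pi\psi-w_j\sin\pi\psi)$, normalized by $a(0)=1$. The function $a$ is strictly decreasing, and $a(\psi+1)=a(\psi)-d$. Put $\vartheta=a^{-1}-\frac12$.

The two polynomials then have the same roots on $\R\cup\{\infty\}$. For $0<\phi<1$, both are positive at $y=0$. By continuity their ratio is positive for all $\phi$.

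(2) Choose $\theta'$ with $\theta_j<\theta'_j<\theta_{j+1}$ for $j<d$, and $\theta'_d=\frac12$. Put $P=-p_\theta/p_\theta(0)+ip_{\theta'}$. The roots of its real and imaginary parts interlace, so all roots of $P$ lie in one open half-plane. It is the lower one, because $\arg P$ decreases at $y=0$.

(3) We need numbers $w_j$ in the upper half-plane whose first $n$ power sums are $(i,0,\dots,0)$. The attainable vectors of power sums form an additive semigroup in $\C^n$ with nonempty interior.

If $\operatorname{Re}\sum_{k=1}^nc_kw^k\geq0$ on the upper half-plane, then this function is a nonnegative multiple of $\im w$. So $(i,0,\dots,0)$ lies in the interior of the convex cone generated by the semigroup. The semigroup contains arbitrarily large balls, and hence it contains every sufficiently large multiple of this vector.

Rescale the $w_j$ accordingly. To increase the degree, repeat each $w_j$ twice and halve it, as often as needed.
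\end{proof}

\begin{thebibliography}{LLL{\textsuperscript{+}}26}
\bibitem[Ati76]{Ati76} M.~F.~Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).
\bibitem[BA82]{BA82} B.~Berndtsson and M.~Andersson, \emph{Henkin--Ramirez formulas with weight factors}, Ann. Inst. Fourier 32 (1982).
\bibitem[Blo10]{Blo10} J.~Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes 50 (2010).
\bibitem[BMT14]{BMT14} A.~Bayer, E.~Macr\`i and Y.~Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. 23 (2014).
\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem[BSW23]{BSW23} J.-M.~Bismut, S.~Shen and Z.~Wei, \emph{Coherent sheaves, superconnections, and Riemann--Roch--Grothendieck}, Progr. Math. 347, 2023.
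\bibitem[CF26]{CF26} Y.~Cheng and S.~Feyzbakhsh, \emph{Stability conditions on threefolds}, arXiv:2607.04788.
\bibitem[Che26]{Che26} Y.~Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.
\bibitem[Eys00]{Eys00} P.~Eyssidieux, \emph{Invariants de von Neumann des faisceaux analytiques coh\'erents}, Math. Ann. 317 (2000).
\bibitem[Fal93]{Fal93} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[Gro91]{Gro91} M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).
\bibitem[HMS08]{HMS08} D.~Huybrechts, E.~Macr\`i and P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).
\bibitem[Li25]{Li25} C.~Li, \emph{A real reduction of the manifold of Bridgeland stability conditions}, arXiv:2506.21995.
\bibitem[Li26]{Li26} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.
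\bibitem[Lin93]{Lin93} P.~A.~Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993).
\bibitem[LLL{\textsuperscript{+}}26]{LLL26} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.
\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem[Mei12]{Mei12} S.~Meinhardt, \emph{Stability conditions on generic complex tori}, Internat. J. Math. 23 (2012).
\bibitem[MF79]{MF79} A.~S.~Mishchenko and A.~T.~Fomenko, \emph{The index of elliptic operators over $C^*$-algebras}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).
\bibitem[MR17]{MR17} T.~Mei and \'E.~Ricard, \emph{Free Hilbert transforms}, Duke Math. J. 166 (2017).
\bibitem[MSY19]{MSY19} T.~Mai, R.~Speicher and S.~Yin, \emph{The free field: realization via unbounded operators and Atiyah property}, arXiv:1905.08187.
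\bibitem[VDN92]{VDN92} D.~Voiculescu, K.~Dykema and A.~Nica, \emph{Free random variables}, CRM Monogr. Ser. 1, 1992.
\end{thebibliography}
\end{document}
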